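\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Compressible Euler equations with variable entropy]
{Long time existence for the compressible Euler equations with variable entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
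We bound from below the lifespan of smooth solutions to the three dimensional compressible Euler
equations with variable entropy, assuming no symmetry. If the sound, the vorticity and the entropy
have sizes $\e$, $\delta$ and $\sigma$, the lifespan is at least
$\min\{e^{c/\e},c/(\delta+\sigma\e^2)\}$. The entropy may be large, as long as it does not trap
sound rays. In particular, the classical bound $c/\e$ for small data improves to $c/\e^2$ if the
initial velocity is irrotational, and to $c/\e^3$ if the gas starts from rest. We also show that, on
the time scale $(\sigma\e^2)^{-1}$, the gas follows an incompressible flow which is started by the
acoustic radiation force. This is therefore the exact time scale on which a state of rest survives
the passage of a sound wave.
\end{abstract}

\maketitle

\section{Introduction}

Using space-time $L^2$ estimates of the kind that Keel, Smith, and Sogge \cite{KSS} applied to
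obstacle problems, we prove long time existence for the three dimensional compressible Euler
equations with variable entropy. A gas at rest at constant pressure is a steady solution, whatever
its entropy distribution. We ask how long the flow stays smooth, and close to such a state, after it
is disturbed by a sound wave of amplitude $\e$.

For constant entropy, much is known. Irrotational flows solve a quasilinear wave equation and exist
for a time $e^{c/\e}$, by John and Klainerman \cite{JK} and Sideris \cite{Si2}. This is sharp for
polytropic gases; see Sideris \cite{Si1}, Christodoulou and Miao \cite{CM}, and Klainerman, Wang,
Yang, and Yu \cite{KWYY}. For vorticity of size $\delta$, following work of Morando and Secchi
\cite{MoSe}, Hou and Yin \cite{HY} obtained the lower bound $\min\{e^{c/\e},c/\delta\}$.

For variable entropy, Godin \cite{G} determined the lifespan of a class of spherically symmetric
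flows, and \cite{Si1} and \cite{Full} concern the formation of singularities. Without symmetry, the
best lower bound that we know of is $c/\e$. It comes from the energy method \cite{Maj} when the
entropy varies by $O(\e)$. When the entropy varies by $O(1)$, it is a rescaled form of the uniform
existence theorem of M\'etivier and Schochet \cite{MeSc}; see also Alazard \cite{Al}. There are two
difficulties in going further. The flow does not remain irrotational, since sound creates vorticity
wherever it crosses an entropy gradient. Moreover, the entropy does not disperse. It stays in the
coefficients of the acoustic equations, and it is itself moved by the flow.

We treat the region that carries the entropy and the vorticity as a penetrable obstacle. A
Keel-Smith-Sogge (KSS) estimate shows that the sound in this region is square integrable in time.
The vorticity, when weighted as in \cite{MeSc}, has a source that is quadratic in the sound. So an
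entropy variation of size $\sigma$ creates only $O(\sigma\e^2)$ of it in total. In turn, vorticity of
size $\mu\lesssim\e^2$ acts on the sound as a compactly supported force. Its $L^2$ norm over a time
$c/\mu$ is $\sqrt{c\mu}$, which the KSS estimate can absorb. We use the KSS estimate for perturbed
operators due to Metcalfe and Sogge \cite{MS1,MS2}. From \cite{MS2} we also take the technique of
handling compactly supported commutators as square integrable forces, after time derivatives and
elliptic regularity have been used near the obstacle.

Square integrability alone controls the motion of the obstacle only up to time $\e^{-2}$. To go
past this, we write the acoustic part of the velocity as the material derivative of a small
displacement, up to quadratic errors. This is close in spirit to the Lagrangian mean of Andrews and
McIntyre \cite{AM}. The displacement is chosen so that no derivatives are lost.

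We turn to the precise statements. Let $q$ be the pressure minus its value at infinity, $u$ the
velocity, $S$ the entropy, and $D_t=\p_t+u\cdot\nabla$. The equations on $\R_+\times\R^3$ are
\begin{equation}\label{i.1}
\kappa(q,S)D_tq+\dv u=0,\qquad \rho(q,S)D_tu+\nabla q=0,\qquad D_tS=0.
\end{equation}
The density $\rho$ and the compressibility $\kappa=\p_q\rho/\rho$ are assumed to be smooth and
positive for $q$ near $0$ and $S\in\R$. We set
$$a(S)=\kappa(0,S),\qquad b(S)=\rho(0,S),\qquad \omega=\curl\bigl(b(S)u\bigr),$$
and choose units in which $a(0)=b(0)=1$. A polytropic gas has
$\rho=(1+\gamma q)^{1/\gamma}e^{-S/\gamma}$.

We call $S_*\in C_c^\infty(\R^3)$ \emph{nontrapping} if every geodesic of the metric
$a(S_*)b(S_*)\,dx^2$ tends to infinity in both directions. This is an open condition, and it holds for
$S_*=0$. It also holds if $\p_r(r^2a(S_*)b(S_*))>0$ for $r=|x|>0$, which allows large variations of
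the entropy. We write $B_r=\{|x|<r\}$ and $\Omega=x\times\nabla$. Since \eqref{i.1} is invariant under
dilations of $(t,x)$, the radius $1$ below is only a normalization.

\begin{theorem}\label{thm1}
Fix an integer $N\ge4$, a number $M>0$, and a nontrapping $S_*\in C_c^\infty(B_1)$. There are
$c,C>0$ with the following property. Let $(q_0,u_0,S_0)\in C_c^\infty(\R^3)$, where $S_0$ and
$\omega_0=\curl(b(S_0)u_0)$ are supported in $B_1$ and $\|S_0-S_*\|_{C^1}\le c$. Suppose that
\begin{equation}\label{i.2}
\sum_{|\alpha|+|\beta|\le N}\|\p_x^\alpha\Omega^\beta(q_0,u_0)\|_2\le\e,\qquad
\|\omega_0\|_{H^{N-1}}\le\delta,\qquad \|S_0\|_{H^N}\le\sigma,
\end{equation}
with $0<\e\le c$, $\delta\le c$ and $\sigma\le M$. Put $\mu=\delta+\sigma\e^2$. Then \eqref{i.1} has a
smooth solution with these data for
\begin{equation}\label{i.3}
0\le t\le\min\{e^{c/\e},\,c/\mu\}.
\end{equation}
On this interval, $\|(q,u)(t)\|_{H^N}\le C(\e+\sqrt\delta)$ and
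\begin{equation}\label{i.4}
\|\omega(t)\|_{H^{N-1}}\le C\mu,\qquad \|S(t)-S_0\|_\infty\le C\sigma(\e+\sqrt\delta+\mu t).
\end{equation}
\end{theorem}

The case $\sigma=0$ is the bound of \cite{HY}, restricted to compactly supported vorticity. Next,
consider small data $\e(-\varphi_1,\nabla\varphi_0,s_0)$ with fixed
$\varphi_0,\varphi_1,s_0\in C_c^\infty$. Here $\omega_0=\e^2b'(\e s_0)\nabla s_0\times\nabla\varphi_0$.
The lifespan is therefore at least $c\e^{-2}$, and at least $c\e^{-3}$ if the gas is initially at
rest. For a fixed large nontrapping entropy and $\omega_0=0$, it is at least $c\e^{-2}$.

Our second result describes the flow at times comparable to $1/\mu$. Fix
$\varphi_0,\varphi_1,s_0\in C_c^\infty(\R^3)$ and an integer $n\ge0$. Let $\sigma=\e^n$ and
$\mu=\sigma\e^2$, and take the data
\begin{equation}\label{i.5}
q_0=-\e\varphi_1,\qquad u_0=\e\, b(\sigma s_0)^{-1}\nabla\varphi_0,\qquad S_0=\sigma s_0,
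\end{equation}
for which $\omega_0=0$. Let $\sigma_*=1$ if $n=0$ and $\sigma_*=0$ otherwise, and assume that
$S_*=\sigma_*s_0$ is nontrapping. The linear sound wave is
$U_*=(q_*,u_*)=(-\p_t\varphi,b(S_*)^{-1}\nabla\varphi)$, where
$$a(S_*)\p_t^2\varphi=\dv\bigl(b(S_*)^{-1}\nabla\varphi\bigr),\qquad
(\varphi,\p_t\varphi)|_{t=0}=(\varphi_0,\varphi_1).$$
It decays exponentially on compact sets, so we may define
\begin{equation}\label{i.6}
\Psi=-\frac12\int_0^\infty\bigl(a'(S_*)q_*^2+b'(S_*)|u_*|^2\bigr)\,dt.
\end{equation}
The limiting system is the incompressible Euler system with density $\varrho=b(\sigma_*s)$,
\begin{equation}\label{i.7}
\begin{cases}
\varrho(\p_\tau v+v\cdot\nabla v)+\nabla\pi=0,\qquad \dv v=0,\qquad \p_\tau s+v\cdot\nabla s=0,\\
s|_{\tau=0}=s_0,\qquad \curl(\varrho v)|_{\tau=0}=\nabla\Psi\times\nabla s_0.
\end{cases}
\end{equation}

\begin{theorem}\label{thm2}
Suppose that \eqref{i.7} has a smooth solution with $v\in C^1([0,\bar\tau];H^m)$ for all $m$, and that
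$\sigma_*s(\tau)$ is nontrapping for $0\le\tau\le\bar\tau$. Let $N\ge4$. There are $C,\nu>0$ such that,
for small $\e$, the solution of \eqref{i.1}, \eqref{i.5} is smooth for $0\le t\le\bar\tau/\mu$ and
satisfies
\begin{align*}
\|\sigma^{-1}S(t)-s(\mu t)\|_{H^N}&\le C\e|\log\e|^2,\\
\|\mu^{-1}\omega(t)-\curl(\varrho v)(\mu t)\|_{H^{N-1}}&\le C\bigl(\e|\log\e|^2+e^{-\nu t}\bigr).
\end{align*}
\end{theorem}

The hypotheses hold for small $\bar\tau$, by the local theory for \eqref{i.7}; see \cite{D}. If
$n\ge1$, then $\varrho=1$, and $\bar\tau$ can be any time before the incompressible flow breaks down.
For $n=0$, the vector $\Psi\nabla s_0$ is the time integral of the acoustic force density that
Karlsen, Augustsson, and Bruus \cite{KAB} obtained by formal averaging. See also \cite{CMD} for
streaming in inhomogeneous gases. Theorem \ref{thm2} justifies this force for a pulse of sound in
an inviscid gas. It also shows that \eqref{i.4} is sharp.

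\begin{corollary}\label{cor}
Suppose that $\nabla s_0\ne0$ and $(a'(S_*),b'(S_*))\ne0$ at some point. Then $\varphi_0,\varphi_1$ can
be chosen so that $\nabla\Psi\times\nabla s_0\not\equiv0$. For any such choice there is $c>0$ such
that, for each small $\tau>0$ and all sufficiently small $\e$,
$$\|\omega(\tau/\mu)\|_2\ge c\mu,\qquad \|S(\tau/\mu)-S_0\|_\infty\ge c\sigma\tau.$$
\end{corollary}

For a polytropic gas, $b'$ never vanishes. Thus every nonconstant nontrapping state of rest is
Lyapunov unstable under perturbations with $\omega_0=0$, and the instability appears on the time
scale $\e^{-2}$. We do not claim that a singularity forms at that time, and we prove nothing about
trapping profiles.

Section 2 contains the KSS estimate and Section 3 the elliptic estimates. In Section 4 we apply
them to the sound waves and to the particle paths. Theorem \ref{thm1} is proved in Section 5, and
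Theorem \ref{thm2} and its corollary in Section 6.

\section{Keel-Smith-Sogge estimates}

We write $\p=(\p_t,\nabla)$ and $\jx=(1+|x|^2)^{1/2}$, and we sum over repeated indices. Norms in
$t$ are taken over $[0,T]$. Given a number $\ell\ge\log(e+T)$, let
$W=\jx^{-2}+\ell^{-1}\jx^{-1}$ and
\begin{gather*}
\|f\|_E=\|f\|_{L^\infty_tL^2_x}+\|W^{1/2}f\|_{L^2_tL^2_x},\\
\|w\|_{E^1}=\|\p w\|_E+\|\jx^{-1}w\|_E,\qquad \|F\|_{E^*}=\|W^{-1/2}F\|_{L^2_tL^2_x}.
\end{gather*}
Implicit constants never depend on $T$ or $\ell$. Applying the Schwarz inequality separately on
$|x|\le T$ and on $|x|>T$, we get
\begin{equation}\label{k.1}
\int\jx^{-2}|f|\,dx\lesssim\|f\|_2,\qquad
\Bigl\|\int\jx^{-2}|f|\,dx\Bigr\|_{L^2_t}\lesssim\ell\|f\|_E.
\end{equation}

Set $P_S=a(S)\p_t^2-\dv(b(S)^{-1}\nabla)$. When $S=S_*$, we write $P_*$, $a_*$ and $b_*$.

\begin{proposition}\label{kss}
Let $S_*\in C_c^\infty(B_1)$ be nontrapping. There is $\theta>0$, depending only on $S_*$, with the
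following property. Let $P=P_*+h^{\alpha\beta}\p_\alpha\p_\beta+h^\alpha\p_\alpha$ have smooth real
coefficients with $h^{\alpha\beta}=h^{\beta\alpha}$ and
\begin{equation}\label{k.2}
|h^{\alpha\beta}|+|\p h^{\alpha\beta}|+|h^\alpha|\le\theta W.
\end{equation}
If $w\in C^\infty([0,T]\times\R^3)$ vanishes for large $x$, then
\begin{equation}\label{k.3}
\|w\|_{E^1}\lesssim\|\p w(0)\|_2+\|Pw\|_{E^*}.
\end{equation}
\end{proposition}

For $S_*=0$ this is a form of the estimate of \cite{MS1,MS2}. The general case is a variant of the
results of Metcalfe, Sterbenz, and Tataru \cite{MST}. We include a proof because \eqref{k.2} differs
from their hypotheses.

\subsection{The flat case}
We begin with some remarks that hold for every $S_*$. After multiplying $P$ by $a_*/(a_*+h^{00})$, we
may assume that $h^{00}=0$. Let
$$\cR=\|\p w(0)\|_2^2+\|Pw\|_{E^*}^2+\|Pw\|_{E^*}\|w\|_{E^1}+\theta\|w\|_{E^1}^2.$$
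If $\cM=m^\gamma(x)\p_\gamma+g(x)$ with $|m|+|\nabla m|\lesssim1$ and $|g|+|\nabla g|\lesssim\jx^{-1}$,
then
\begin{equation}\label{k.4}
\Bigl|\int_0^t\!\int P_*w\,\cM w\,dx\,dt'\Bigr|\lesssim\cR,\qquad 0\le t\le T.
\end{equation}
Indeed, $(P-P_*)w\,\cM w$ equals
$$\p_\alpha(h^{\alpha\beta}\p_\beta w\,\cM w)-\tfrac12\p_\gamma(m^\gamma h^{\alpha\beta}\p_\alpha w\p_\beta w)
+O\bigl(\theta W|\p w|(|\p w|+\jx^{-1}|w|)\bigr).$$
The choice $\cM=\p_t$ and Hardy's inequality give
\begin{equation}\label{k.5}
\|\p w\|_{L^\infty_tL^2_x}^2+\|\jx^{-1}w\|_{L^\infty_tL^2_x}^2\lesssim\cR.
\end{equation}
For $\cM=f(r)\p_r+g(r)$ and $\Box=\p_t^2-\Delta$, integration by parts yields
\begin{multline}\label{k.6}
\int\Box w\,\cM w\,dx=\frac{d}{dt}\int w_t\,\cM w\,dx
+\int\Bigl(\frac{f'}2+\frac fr-g\Bigr)(w_t^2-|\nabla w|^2)\,dx\\
+\int\Bigl(f'w_r^2+\frac fr(|\nabla w|^2-w_r^2)-\frac12(\Delta g)w^2\Bigr)dx.
\end{multline}

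Now let $S_*=0$. Following Rodnianski \cite{St}, take $f=r/(r+R)$ and $g=f/r$ with $R\ge1$. Then
$f/r\ge f'=R(r+R)^{-2}$ and $-\Delta g=2Rr^{-1}(r+R)^{-3}$. Hence \eqref{k.4}--\eqref{k.6} give
$$\int_0^T\!\!\int_{B_R}\bigl(R^{-1}|\p w|^2+R^{-3}w^2\bigr)dx\,dt\lesssim\cR.$$
We multiply by $R^{-1}+\ell^{-1}$ and sum over dyadic $R\le2(1+T)$. For $|x|\ge T$ we use
$W\lesssim1/T$ and \eqref{k.5}. The result is $\|w\|_{E^1}^2\lesssim\cR$, which is \eqref{k.3} if
$\theta$ is small.

\subsection{The stationary case}
Next let $P=P_*$. We use the classical decay of local energy for nontrapping, compactly supported
perturbations in three dimensions; see \cite{V}, \cite{R} and \cite[\S4.6]{DZ}. It states that for each
$R$ there is $\nu>0$ such that solutions of $P_*y=0$ with data supported in $B_R$ satisfy
\begin{equation}\label{k.7}
\|\p y(t)\|_{L^2(B_R)}+\|y(t)\|_{L^2(B_R)}\le C_Re^{-\nu t}\|\p y(0)\|_2.
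\end{equation}
(The bound for $y$ follows from the one for $\p y$. The latter shows that $y(t)$ converges
exponentially on every ball to a constant, and this constant is zero by Hardy's inequality.)

We argue with cutoffs as in \cite{SS}. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and let $z$ solve
$\Box z=P_*w$ with the same data as $w$. The flat case bounds $\|z\|_{E^1}$. The function
$y=w-(1-\chi)z$ has data supported in $B_2$ and solves $P_*y=\chi P_*w+[\Box,\chi]z$. By \eqref{k.7},
Duhamel's principle and Young's inequality, the right side of \eqref{k.3} controls $y$ and $\p y$ in
$(L^2_t\cap L^\infty_t)L^2(B_2)$. It therefore controls $w$ and $\p w$ there. Applying the flat case to
$(1-\chi)w$ gives \eqref{k.3} for $P_*$.

\subsection{The general case}
Put $\cR'=\cR+\|w\|_{L^2_tL^2(B_8)}\|w\|_{E^1}$. We first show that
\begin{equation}\label{k.8}
\|\p w\|_{L^2_tL^2(B_2)}^2\lesssim\cR'.
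\end{equation}
Take a smooth $f$ with $f=0$ for $r\le1$, $f'>0$ on $(1,8)$, and $f=1$ for $r\ge8$. Let $g=f'/2+f/r$.
Then $\Delta g=0$ for $r\ge8$, and $P_*=\Box$ on the support of $f$. Thus \eqref{k.4}--\eqref{k.6} give
\begin{equation}\label{k.9}
\|\nabla w\|^2_{L^2_tL^2(3<|x|<6)}\lesssim\cR'.
\end{equation}

To move inward we use an escape function, as in \cite{MRS}. Let $0\le\chi_1\in C_c^\infty(B_4)$ equal
$1$ on $B_3$, and let $\chi_2\in C_c^\infty(B_5)$ equal $1$ on $B_4$. Let
$\lambda(x,\zeta)=(a_*b_*)^{-1/2}|\zeta|$, and let $x(t)$ be the position along the Hamilton flow of
$\lambda$ starting at $(x,\zeta)$. Set
$$\eta(x,\zeta)=\frac12\int_0^\infty\bigl(\chi_1(x(-t))-\chi_1(x(t))\bigr)\,dt.$$
By the nontrapping hypothesis, the range of integration is bounded, locally uniformly in
$(x,\zeta)$. So $\eta$ is smooth for $\zeta\ne0$. It is odd and homogeneous of degree $0$ in $\zeta$,
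and $\{\lambda,\eta\}=\chi_1$.

Let $\cM$ be a real first order pseudodifferential operator with principal symbol
$i\chi_2\lambda\eta$ and kernel compactly supported in $B_6\times B_6$. We choose it skew-adjoint for
the inner product $(\cdot,\cdot)$ of $L^2(a_*dx)$. Then \eqref{k.4} still holds. To see this,
integrate by parts once in $\iint h^{\alpha\beta}\p_\alpha\p_\beta w\,\cM w$. Every resulting term is
clearly $O(\theta\|w\|_{E^1}^2)$, except for the time integral of
$$\int h^{\alpha\beta}\p_\beta w\,\cM\p_\alpha w\,dx
=\tfrac12\bigl([h^{\alpha\beta}/a_*,\cM]\p_\alpha w,\p_\beta w\bigr).$$
The $L^2$ norm of the commutator of $\cM$ with a function is controlled by the Lipschitz norm of
that function \cite[\S3.6]{T}. So this term obeys the same bound.

The operator $L=-a_*^{-1}\dv(b_*^{-1}\nabla)$ is symmetric for $(\cdot,\cdot)$, and hence
$$\int P_*w\,\cM w\,dx=\frac{d}{dt}(w_t,\cM w)+\frac12([L,\cM]w,w).$$
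The principal symbol of $\frac12[L,\cM]$ is $\lambda^2\chi_1+\lambda^2\eta\{\lambda,\chi_2\}$, and the
second summand is supported in $4\le|x|\le5$. Therefore $\frac12([L,\cM]w,w)$ equals
$$\int\chi_1b_*^{-1}|\nabla w|^2dx
+O\bigl(\|w\|_{H^1(3<|x|<6)}^2+\|w\|_{H^1(B_8)}\|w\|_{L^2(B_8)}\bigr).$$
With \eqref{k.5} and \eqref{k.9}, this gives $\|\nabla w\|^2_{L^2_tL^2(B_3)}\lesssim\cR'$. Finally, use
\eqref{k.4} with $\cM$ equal to multiplication by a nonnegative function in $C_c^\infty(B_3)$ which is
$1$ on $B_2$. This bounds $w_t$ on $B_2$ and proves \eqref{k.8}.

We now apply the flat case to $(1-\chi)w$ and the operator $\Box+P-P_*$. The commutator with $\chi$ is
controlled by \eqref{k.8}. We find $\|w\|_{E^1}^2\lesssim\cR'$, and so, for small $\theta$,
\begin{equation}\label{k.10}
\|w\|_{E^1}\lesssim\|\p w(0)\|_2+\|Pw\|_{E^*}+\|w\|_{L^2_tL^2(B_8)}.
\end{equation}

It remains to remove the last term. Since $h^{00}=0$, we can write $(P-P_*)w=F_0+\dv F$ with
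$\|(F_0,F)\|_{E^*}\lesssim\theta\|w\|_{E^1}$. Split $w=w_1+w_2$, where $P_*w_1=Pw-F_0$,
$P_*w_2=-\dv F$, and $w_2$ has zero data. The stationary case bounds $w_1$. For
$G\in C_c^\infty((0,T)\times B_8)$, let $z$ solve $P_*z=G$ with zero data at $t=T$. By the stationary
case with time reversed,
$$\Bigl|\iint w_2G\Bigr|=\Bigl|\iint F\cdot\nabla z\Bigr|\lesssim\|F\|_{E^*}\|G\|_{L^2_tL^2_x}.$$
Thus $\|w\|_{L^2_tL^2(B_8)}\lesssim\|\p w(0)\|_2+\|Pw\|_{E^*}+\theta\|w\|_{E^1}$. Inserting this in
\eqref{k.10} completes the proof of Proposition \ref{kss}.

\section{Elliptic estimates}

In this section, time is fixed, $N\ge4$, and $S\in C_c^\infty(B_2)$ satisfies $\|S\|_{H^N}\le M_1$.
We write $a=a(S)$ and $b=b(S)$, and constants may depend on $M_1$. For a vector field $z$, put
$$\mathbf Dz=(\dv z,\curl(bz)).$$

\subsection{Div-curl estimates}
We have $\curl z=b^{-1}(\curl(bz)-\nabla b\times z)$, and $H^{N-1}$ multiplies $H^k$ into itself for
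$0\le k\le N-1$. The usual interior estimate and induction on $k$ therefore give
\begin{equation}\label{e.1}
\|z\|_{H^k(B_r)}\lesssim\|\mathbf Dz\|_{H^{k-1}(B_{r'})}+\|z\|_{L^2(B_{r'})},\qquad
1\le k\le N,\quad r<r'.
\end{equation}
For fields on the whole space, the last term can be removed.

\begin{lemma}\label{dc}
If $z\in H^N(\R^3)$, $r\ge3$ and $1\le k\le N$, then
\begin{align}
\|z\|_{H^k(B_r)}&\lesssim\|\mathbf Dz\|_{H^{k-1}(B_{r+1})}+\int\jx^{-2}|\mathbf Dz|\,dx,\label{e.2}\\
\|\jx^{-1}\nabla z\|_2&\lesssim\|\jx^{-1}\mathbf Dz\|_2+\int\jx^{-2}|\mathbf Dz|\,dx.\label{e.3}
\end{align}
\end{lemma}

Let $\mathbb P$ be the Leray projection, and put $z^0=z+\mathbb P((b-1)z)$. Then
$(\dv z^0,\curl z^0)=\mathbf Dz$. The field $z-z^0$ is divergence free. It is thus orthogonal to the
curl free field $bz-z^0=b(z-z^0)+(b-1)z^0$, and hence
$$\|z-z^0\|_2\lesssim\|z^0\|_{L^2(B_2)}.$$
By the Biot-Savart law, $|z^0|\lesssim|x|^{-2}*|\mathbf Dz|$. The right side of \eqref{e.2} therefore
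controls $z^0$ in $L^2(B_{r+1/2})$, and so it controls $z$ there. Now \eqref{e.2} follows from
\eqref{e.1}.

On $B_3$, the bound \eqref{e.3} follows from \eqref{e.2}. The field $z-z^0$ is harmonic outside $B_2$,
so $\|\nabla(z-z^0)\|_{L^2(|x|>3)}\lesssim\|z-z^0\|_2$. Lastly, $\nabla z^0$ is a singular integral of
$\mathbf Dz$, and $\jx^{-2}$ is an $A_2$ weight on $\R^3$. Thus
$\|\jx^{-1}\nabla z^0\|_2\lesssim\|\jx^{-1}\mathbf Dz\|_2$ by \cite[Chapter V]{Ste}. This proves the
lemma.

If $\varpi\in C_c^\infty(B_2)$ is divergence free, there is a unique $\cK\varpi\in L^2$ with
$\mathbf D\cK\varpi=(0,\varpi)$. Indeed, $\mathbb Pb$ is coercive on divergence free fields, and
$\cK\varpi=(\mathbb Pb)^{-1}\curl(-\Delta)^{-1}\varpi$. This field lies in every $H^m$, and
\eqref{e.2} gives
\begin{equation}\label{e.4}
\|\cK\varpi\|_{H^N(B_3)}\lesssim\|\varpi\|_{H^{N-1}}.
\end{equation}

\subsection{Recovering spatial derivatives}
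In the next lemma, $V_j$ should be thought of as the $j$th time derivative of a sound wave.

\begin{lemma}\label{rec}
Let $V_j=(p_j,z_j)$, $0\le j\le N$, be smooth, where $p_j$ is a scalar and $z_j$ a vector field. Put
$$R_j=(ap_{j+1}+\dv z_j,\ bz_{j+1}+\nabla p_j),\qquad 0\le j<N.$$
Then, with all norms on the right taken over $B_5$,
\begin{multline}\label{e.5}
\sum_{j\le N}\|V_j\|_{H^{N-j}(B_4)}\lesssim\|z_0\|_{L^2}+\|\curl(bz_0)\|_{H^{N-1}}+\|p_N\|_{L^2}\\
+\sum_{j<N}\bigl(\|p_j\|_{H^1}+\|R_j\|_{H^{N-1-j}}\bigr).
\end{multline}
\end{lemma}

Call the right side $J$. The second component of $R_j$ shows that
$\|z_{j+1}\|_{L^2(B_5)}\lesssim J$, and its curl is $\curl(bz_{j+1})$. So $J$ controls every
$\|V_j\|_{L^2(B_5)}$, as well as $\|\curl(bz_j)\|_{H^{N-1-j}(B_5)}$ for $j<N$. By \eqref{e.1},
$$\|V_j\|_{H^k(B_r)}\lesssim\|V_{j+1}\|_{H^{k-1}(B_{r'})}+J,\qquad 1\le k\le N-j,\quad 4\le r<r'\le5.$$
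Iterating this inequality proves \eqref{e.5}.

\section{Estimates for the sound waves and the particle paths}

Let $(q,u,S)$ be a smooth solution of \eqref{i.1} on $[0,T]$ which vanishes for large $x$. Put
$$U=(q,u),\qquad Z=\{\p,\Omega\},\qquad |U|_k=\sum_{|\alpha|\le k}|Z^\alpha U|,\qquad
\cN=\bigl\||U|_N\bigr\|_E.$$
We assume throughout this section that $\cN$ is small. Until Lemma \ref{lag}, we also assume that
\begin{equation}\label{n.1}
\supp S(t)\cup\supp\omega(t)\subset B_2,\qquad\|S(t)\|_{H^N}\le M_1,\qquad 0\le t\le T.
\end{equation}

\subsection{Preliminaries}
The weighted Sobolev inequality $\jx|f(x)|\lesssim\sum_{|\alpha|\le2}\|Z^\alpha f\|_2$ (see
\cite{K,KSS}) gives
\begin{equation}\label{n.2}
|U|_{N-2}\lesssim\cN\jx^{-1}\le\ell\cN W,\qquad
\bigl\||U|_{N-2}|U|_N\bigr\|_{E^*}\lesssim\ell\cN^2.
\end{equation}
Since $N\ge4$, a product of terms $Z^\alpha U$ of total order at most $N+1$ has at most one factor of
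order greater than $N-2$. Thus \eqref{n.2} will handle the nonlinear terms in the region where $S=0$.

Near the origin we use the norms $[f]_k=\sum_{|\alpha|\le k}\|\p^\alpha f(t)\|_{L^2(B_6)}$. Note that
$\|[U]_N\|_{L^2_t\cap L^\infty_t}\lesssim\cN$. By Sobolev embedding,
\begin{equation}\label{n.3}
[fg]_k\lesssim[f]_{k_1}[g]_{k_2}\qquad\text{if }k\le\min(k_1,k_2)\text{ and }k_1+k_2\ge k+2.
\end{equation}
As $\p_tS=-u\cdot\nabla S$, we have $[\p_tS]_{N-1}\lesssim[U]_N[S]_N$, and so $[S]_N\lesssim1$. The chain
rule and \eqref{n.3} then show that, for any smooth function $G$,
\begin{equation}\label{n.4}
[G(U,S)]_N\lesssim1,\qquad[\p_t(G(U,S))]_{N-1}\lesssim[U]_N.
\end{equation}
The second bound says that the coefficients, although they may be large, have time derivatives
that are small and square integrable.

We need two consequences of \eqref{i.1}. For the first, let
$$H(q,S)=\int_0^q\frac{b(S)}{\rho(q',S)}\,dq'=q-\tfrac12a(S)q^2+O(q^3),\qquad
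\mathcal B=H+\tfrac12b|u|^2.$$
We have $D_t(bu)=-\nabla H+(\p_SH)\nabla S$ and
$u\cdot\nabla(bu)=\nabla(\frac12b|u|^2)+\frac12|u|^2\nabla b-u\times\omega$. Therefore
\begin{equation}\label{n.5}
\p_t(bu)+\nabla\mathcal B=\mathcal F,\qquad \p_t\omega=\curl\mathcal F,\qquad
\mathcal F=u\times\omega+\Lambda\nabla S,
\end{equation}
where $\Lambda=\p_SH-\frac12b'(S)|u|^2$. For a smooth function $G$,
\begin{equation}\label{n.6}
\Lambda=\mathcal Q_S(U)+q^3G(q,S),\qquad \mathcal Q_S(U)=-\tfrac12\bigl(a'(S)q^2+b'(S)|u|^2\bigr).
\end{equation}

The second consequence is the wave equation
$$D_t(\kappa D_tq)-\dv(\rho^{-1}\nabla q)=\p_iu^j\p_ju^i.$$
We write it as
\begin{equation}\label{n.7}
Pq=F,\qquad P=P_S+g^{\alpha\beta}(U,S)\p_\alpha\p_\beta,\qquad g^{\alpha\beta}(0,S)=0,
\end{equation}
where $F$ is a sum of terms of the forms $G(U,S)\,\p U\,\p U$ and $G(U,S)\,q\,\nabla S\cdot\nabla q$.
We claim that
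\begin{equation}\label{n.8}
\|P\p_t^jq\|_{E^*}\lesssim\ell\cN^2,\qquad 0\le j\le N-1.
\end{equation}
Outside $B_2$ we have $|P\p_t^jq|\lesssim|U|_{N-2}|U|_N$, and \eqref{n.2} applies. On $B_6$ we have
$[F]_{N-1}\lesssim[U]_N^2$. In the commutator $[P,\p_t^j]q$, at least one time derivative falls on a
coefficient. By \eqref{n.3} and \eqref{n.4}, its $L^2(B_6)$ norm is bounded by a sum of terms
$$[\p_tG]_{N-1}[\p^2q]_{N-2}+[\p_t\nabla G]_{N-2}[\p q]_{N-1}\lesssim[U]_N^2.$$
This proves \eqref{n.8}.

Similarly, $(a\p_tq+\dv u,\ b\p_tu+\nabla q)$ is a sum of terms $G(U,S)\,U\,\p U$. Applying $\p_t^j$,
we see that the quantities $R_j$ of Lemma \ref{rec} satisfy
\begin{equation}\label{n.9}
\sum_{j<N}\|R_j\|_{H^{N-1-j}(B_5)}\lesssim[U]_N^2\qquad\text{when }V_j=\p_t^jU.
\end{equation}

\subsection{The sound waves}
The following is our main $L^2$ estimate.

\begin{proposition}\label{sound}
Let $S_*\in C_c^\infty(B_1)$ be nontrapping. There is $\theta_*>0$, depending only on $S_*$, with the
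following property. If \eqref{n.1} holds, $\sup_t\|S(t)-S_*\|_{C^1}\le\theta_*$, and $\ell\cN$ is small
enough in terms of $S_*$, $N$ and $M_1$, then
\begin{equation}\label{n.10}
\cN\lesssim\bigl\||U|_N(0)\bigr\|_2+(1+\sqrt T)\,\|\omega\|_{L^\infty_tH^{N-1}}.
\end{equation}
Moreover, \eqref{k.3} holds for the operator $P$ in \eqref{n.7}.
\end{proposition}

By \eqref{n.2} and $|\p_tS|\lesssim|u|$, both $P_S$ and $P$ satisfy the hypotheses of Proposition
\ref{kss}. This gives the last statement. Let $\cI$ be the right side of \eqref{n.10} plus $\ell\cN^2$.
It suffices to show that $\cN\lesssim\cI$.

\subsubsection{No derivatives}
We first write $\omega$ as the curl of a compactly supported field. The field
$z=\curl(-\Delta)^{-1}\omega$ is curl free on the simply connected set $|x|>2$. There it equals
$\nabla\psi$, and we take $\psi$ to have mean zero on $2<|x|<3$. Fix $\chi\in C_c^\infty(B_3)$ equal
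to $1$ near $\overline{B_2}$, and put $m=z-\nabla((1-\chi)\psi)$. Then $m$ is supported in $B_3$ and
$\curl m=\omega$. By Poincar\'e's inequality, $\|m\|_{H^1}\lesssim\|\omega\|_2$. The map $\omega\mapsto m$
is linear and independent of time, so \eqref{n.5} gives
$\|\p_t^{j+1}m\|_2\lesssim\|\p_t^j\mathcal F\|_{H^1}$.

We now have $bu=\nabla\phi+m$, with $\phi$ vanishing for large $x$. Let $\Pi=\p_t\phi+\mathcal B$. By
\eqref{n.5}, $\nabla\Pi=\mathcal F-\p_tm$. Hence $\Pi$ is supported in $B_3$, and
$$\|\Pi\|_2+\|\p_t\Pi\|_2\lesssim[\mathcal F]_2\lesssim[U]_N^2.$$
The first equation of \eqref{i.1} becomes
\begin{equation}\label{n.11}
P_S\phi=(\kappa D_tq-a\p_t\mathcal B)+a\p_t\Pi+\dv(m/b).
\end{equation}
The term in parentheses is $O(|U||U|_1)$, since $\mathcal B-q$ vanishes to second order at $U=0$. So
$\|P_S\phi\|_{E^*}+\|\p\phi(0)\|_2\lesssim\cI$. As $|U|\lesssim|\p\phi|+|m|+|\Pi|$, Proposition \ref{kss}
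gives
\begin{equation}\label{n.12}
\|\phi\|_{E^1}+\|U\|_E\lesssim\cI.
\end{equation}

\subsubsection{Derivatives in $B_4$}
By \eqref{n.8} and Proposition \ref{kss}, we have $\|\p_t^jq\|_{E^1}\lesssim\cI$ for $j\le N-1$. We apply
Lemma \ref{rec} at each time with $V_j=\p_t^jU$, and use \eqref{n.9} and \eqref{n.12}. This gives
\begin{equation}\label{n.13}
\bigl\||U|_N\bigr\|_{(L^2_t\cap L^\infty_t)L^2(B_4)}\lesssim\cI.
\end{equation}

\subsubsection{Derivatives outside $B_4$}
For $|x|>3$, the functions $S$, $m$ and $\Pi$ vanish. There $\p\phi=(-\mathcal B,u)$ is a smooth function
of $U$ which is invertible near $0$. Hence $|\p\phi|_k$ and $|U|_k$ are comparable for $k\le N$, and
\eqref{n.11} takes the form
$$\tilde P\phi=0,\qquad \tilde P=\Box+\tilde g^{\alpha\beta}(U)\p_\alpha\p_\beta,\qquad
\tilde g^{\alpha\beta}(0)=0.$$
Let $\tilde\chi\in C_c^\infty(B_4)$ equal $1$ near $\overline{B_3}$, and let $w=(1-\tilde\chi)Z^\alpha\phi$
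with $|\alpha|\le N$. Since $Z$ commutes with $\Box$,
$$|\tilde Pw|\lesssim|U|_{N-2}|U|_N+\mathbf 1_{B_4}\bigl(|\phi|+|U|_N\bigr).$$
By \eqref{n.2}, \eqref{n.12}, \eqref{n.13} and the flat case of Proposition \ref{kss}, we get
$\|w\|_{E^1}\lesssim\cI$. This controls $|U|_N$ outside $B_4$ and completes the proof of Proposition
\ref{sound}.

\subsection{The particle paths}
The velocity is not known to be integrable in time. The next result is a substitute for this.

\begin{proposition}\label{disp}
If \eqref{n.1} holds, then $u=\cK\omega+D_t\xi+\tilde u$, where
$$\|\xi\|_{L^\infty_tH^N(B_3)}\lesssim\cN,\qquad\|\tilde u\|_{L^1_tH^N(B_3)}\lesssim\ell\cN^2.$$
\end{proposition}

Let $K=\log(\rho(q,S)/b(S))$. Then $K=qG(q,S)$ with $G$ smooth, and $D_tK=-\dv u$. Let
$\psi\in\dot H^1$ solve $\dv(b^{-1}\nabla\psi)=-K$, and put $\xi=b^{-1}\nabla\psi$. Since $K$ and $b-1$
are smooth and compactly supported, $\xi$ is smooth in $t$ with values in every $H^m$. We have
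$\mathbf D\xi=(-K,0)$. By Lemma \ref{dc} and \eqref{k.1}, the quantity
$\Xi(t)=\|\xi\|_{H^N(B_4)}+\|\jx^{-1}\nabla\xi\|_2$ satisfies
$$\|\Xi\|_{L^\infty_t}\lesssim\cN,\qquad\|\Xi\|_{L^2_t}\lesssim\ell\cN.$$

Define $\tilde u=u-\cK\omega-D_t\xi$. Using $D_tb=0$, we compute
\begin{align*}
\dv D_t\xi&=D_t\dv\xi+\p_iu^j\p_j\xi^i=\dv u+\p_iu^j\p_j\xi^i,\\
\curl(bD_t\xi)&=D_t\curl(b\xi)+\nabla u^j\times\p_j(b\xi)=\nabla u^j\times\p_j(b\xi).
\end{align*}
Thus $\mathbf D\tilde u=-(\p_iu^j\p_j\xi^i,\ \nabla u^j\times\p_j(b\xi))$. This is quadratic and contains
only first derivatives. By \eqref{e.2},
$$\|\tilde u\|_{H^N(B_3)}\lesssim\bigl\|\jx^{-1}|U|_N\bigr\|_2\,\Xi(t).$$
The Schwarz inequality in $t$ finishes the proof.

Let $X(t,y)$ be the flow of $u$, and let $\nabla X$ be its Jacobian matrix. We now replace \eqref{n.1}
by a hypothesis on $X$.

\begin{lemma}\label{lag}
Let $S_0$ and $\omega_0$ be supported in an open ball $\cD$, with $\|S_0\|_{H^N}\le M$. Suppose that
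for $0\le t\le T$,
\begin{equation}\label{n.14}
X(t,\cD)\subset B_2,\qquad\|X(t)\|_{H^N(\cD)}\le M_0,\qquad\det\nabla X\ge\tfrac12\ \text{ on }\cD.
\end{equation}
Then, with constants depending on $M$, $M_0$ and $\cD$,
\begin{equation}\label{n.15}
\|f\circ X\|_{H^k(\cD)}\approx\|f\|_{H^k(X(\cD))},\qquad0\le k\le N.
\end{equation}
Moreover, \eqref{n.1} holds with $\|S(t)\|_{H^N}\lesssim\|S_0\|_{H^N}$, and
\begin{gather}
\omega\circ X=\frac{\nabla X}{\det\nabla X}\bigl(\omega_0+\nabla\Theta\times\nabla S_0\bigr),\qquad
\Theta(t)=\int_0^t\Lambda\circ X\,dt',\label{n.16}\\
\|\omega(t)\|_{H^{N-1}}\lesssim\|\omega_0\|_{H^{N-1}}+\|S_0\|_{H^N}\,\cN^2,\label{n.17}\\
\Bigl\|X(t)-\id-\int_0^t(\cK\omega)\circ X\,dt'\Bigr\|_{H^N(\cD)}\lesssim\cN+\ell\cN^2.\label{n.18}
\end{gather}
\end{lemma}

Both $\nabla X$ and its inverse are bounded in $H^{N-1}(\cD)$. So \eqref{n.15} follows from the chain
rule, by induction on $k$. Since $S\circ X=S_0$, this gives the bound for $S$. If we identify $\omega$
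with a closed $2$-form, then \eqref{n.5} reads $(\p_t+\mathcal L_u)\omega=d\Lambda\wedge dS$, where
$\mathcal L_u$ is the Lie derivative. Pulling back by $X$ and integrating in time gives \eqref{n.16}. In
particular, $S$ and $\omega$ are supported in $X(\cD)$, and \eqref{n.1} holds.

By \eqref{n.6} and \eqref{n.15}, we have
$\|\Theta\|_{H^N(\cD)}\lesssim\int_0^T[U]_N^2\,dt\lesssim\cN^2$. This yields \eqref{n.17}. Finally,
$\p_tX=u\circ X$ and $(D_t\xi)\circ X=\p_t(\xi\circ X)$. So \eqref{n.18} follows from Proposition
\ref{disp} and \eqref{n.15}.

\section{Long time existence}

Here we prove Theorem \ref{thm1}. We may assume that $\delta\le\e^2$. Otherwise, replace $\e$ by
$\sqrt\delta$. This changes $\mu$ by a factor of at most $1+M$, and $e^{c/\sqrt\delta}\ge c^2/(2\delta)$.
So the general case follows after decreasing $c$. In particular, we now have $\mu\lesssim\e^2$.

Let $T_0$ be the right side of \eqref{i.3}, and fix $\ell=\log(e+T_0)$. Then
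\begin{equation}\label{g.1}
\e\ell\le3c,\qquad\mu(1+\sqrt{T_0})\le\mu+\sqrt{c\mu}\lesssim\sqrt c\,\e.
\end{equation}
The system \eqref{i.1} is symmetric hyperbolic. It has a local smooth solution, which vanishes for
large $x$. This solution continues as long as $(U,S)$ is bounded in $H^N$ and $q$ is small \cite{Maj}.

By \eqref{i.1}, $\p_t^jU$ is a sum of products of spatial derivatives of $(U,S)$ of total order $j$,
with smooth coefficients. Each product contains a derivative of $U$ when $j\ge1$. Hence \eqref{i.2}
and Sobolev embedding give $\||U|_N(0)\|_2\lesssim\e$.

Suppose that the solution exists on $[0,T]$, with $T\le T_0$, and satisfies
\begin{equation}\label{g.2}
\cN\le A\e,\qquad\sup_{0\le t\le T}\|X(t)-\id\|_{H^N(B_1)}\le\sqrt c.
\end{equation}
By continuity, it is enough to improve both bounds by a factor of two. We first choose $A$ large and
then $c$ small. The implicit constants below depend on neither.

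\subsection{The entropy and the vorticity}
For small $c$, \eqref{g.2} implies \eqref{n.14} with $\cD=B_1$. Lemma \ref{lag} gives \eqref{n.1} and
$$\|S(t)\|_{H^N}\lesssim\sigma,\qquad\|\omega(t)\|_{H^{N-1}}\lesssim\delta+\sigma A^2\e^2\le A^2\mu.$$
At a point $X(t,y)$ with $y\in B_1$, the difference $S(t)-S_0$ equals $S_0(y)-S_0(X(t,y))$. At a point
$y\in B_1$, it equals $S(t,y)-S(t,X(t,y))$. At all other points it vanishes. Therefore
\begin{equation}\label{g.3}
\|S(t)-S_0\|_\infty\lesssim\sigma\|X(t)-\id\|_{L^\infty(B_1)}.
\end{equation}
Both $S(t)$ and $S_0$ are bounded in $C^2$. By interpolation, $\|S(t)-S_*\|_{C^1}\lesssim c^{1/4}$.

\subsection{Closing the estimates}
Since also $\ell\cN\le3Ac$, Proposition \ref{sound} applies when $c$ is small. With \eqref{g.1}, it gives
$$\cN\le C_0\bigl(\e+A^2\sqrt c\,\e\bigr).$$
We take $A=4C_0$ and $A^2\sqrt c\le1$. Then $\cN\le2C_0\e=A\e/2$.

It now follows from \eqref{n.17} that $\|\omega(t)\|_{H^{N-1}}\lesssim\mu$. By \eqref{n.18}, \eqref{e.4}
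and \eqref{n.15},
$$\|X(t)-\id\|_{H^N(B_1)}\lesssim\e+\ell\e^2+\mu t\lesssim\e+\mu t\lesssim c.$$
This is less than $\sqrt c/2$ for small $c$. So the solution exists on $[0,T_0]$. The last two
estimates and \eqref{g.3} give \eqref{i.4}, and Theorem \ref{thm1} is proved.

\section{The limiting flow}

We now prove Theorem \ref{thm2}. Constants may depend on $N$, on the profiles in \eqref{i.5}, and on the
solution of \eqref{i.7}. Let $Y(\tau)$ be the flow of $v$, and let $\cD$ be an open ball containing
$\supp s_0$. After a dilation, we may assume that $Y(\tau,\overline\cD)\subset B_1$ for
$\tau\le\bar\tau$. We fix $\ell=\log(e+\bar\tau/\mu)\lesssim|\log\e|$.

\subsection{Preliminaries}
Apply \eqref{k.7} to the time derivatives of $\varphi$ and use elliptic regularity. This shows that all
derivatives of $U_*$ decay exponentially on every ball. Fix $\nu>0$ so that they are $O(e^{-\nu t})$ on
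$B_6$. As $[P_*,\p^\alpha]$ is supported in $B_1$, Proposition \ref{kss} also gives
$\|\p^\alpha q_*\|_E\lesssim1$ for each $\alpha$. We put
$$\Psi_t=\int_t^\infty\mathcal Q_{S_*}(U_*)\,dt',$$
so that $\Psi_0=\Psi$ and $\|\Psi_t\|_{H^N(\cD)}\lesssim e^{-\nu t}$.

Let $\varpi=\curl(\varrho v)$. The computations that led to \eqref{n.5} and \eqref{n.16} apply to
\eqref{i.7}, with $\Lambda\nabla S$ replaced by $-\frac12|v|^2\nabla\varrho$. They give
\begin{equation}\label{l.1}
\varpi\circ Y=\nabla Y(\nabla\Gamma\times\nabla s_0),\qquad
\Gamma(\tau)=\Psi-\frac{\sigma_*}2b'(S_*)\int_0^\tau|v\circ Y|^2d\tau'.
\end{equation}
From now on, $v$, $s$, $\varrho$, $\varpi$, $Y$ and $\Gamma$ are evaluated at $\tau=\mu t$. Define
$$d(t)=\|X-Y\|_{H^N(\cD)}+\|\e^{-2}\Theta+\Psi_t-\Gamma\|_{H^N(\cD)}.$$
Then $d(0)=0$. We assume that $d\le\sqrt\e$ and $\cN\le\sqrt\e$ on an interval $[0,T]$ with
$T\le\bar\tau/\mu$, and we improve both bounds for small $\e$.

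Since $\det\nabla Y=1$, the hypotheses of Lemma \ref{lag} hold. The map $Y^{-1}\circ X$ is uniformly
close to the identity on $\overline\cD$, so its image contains $\supp s_0$. Hence $s$ and $\varpi$ are
supported in $X(\cD)$. If $G$ is smooth with bounded derivatives, then
$\|G\circ X-G\circ Y\|_{H^N(\cD)}\lesssim\|X-Y\|_{H^N(\cD)}$. We have
$(\sigma^{-1}S-s)\circ X=s\circ Y-s\circ X$, and we can compare \eqref{n.16} with \eqref{l.1} in the same
way. By \eqref{n.15},
\begin{equation}\label{l.2}
\|\sigma^{-1}S-s\|_{H^N}\lesssim\|X-Y\|_{H^N(\cD)},\qquad
\|\mu^{-1}\omega-\varpi\|_{H^{N-1}}\lesssim d+e^{-\nu t}.
\end{equation}
Since $|\sigma-\sigma_*|\le\e$, it follows that $\|S-\sigma_*s\|_{H^N}\lesssim d+\e$.

Let $v^\e=\mu^{-1}\cK\omega$. Then
$v^\e-v=\cK\bigl(\mu^{-1}\omega-\varpi-\curl((b(S)-\varrho)v)\bigr)$. So \eqref{e.4} gives
\begin{equation}\label{l.3}
\|v^\e\|_{H^N(B_3)}\lesssim1,\qquad\|v^\e\circ X-v\circ Y\|_{H^N(\cD)}\lesssim d+e^{-\nu t}+\e.
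\end{equation}

By compactness, we can divide $[0,\bar\tau]$ into finitely many intervals, independent of $\e$, with the
following property. On each of them, $\sigma_*s$ stays within $\theta_*/2$ in $C^1$ of a single
nontrapping profile, where $\theta_*$ is the constant of Proposition \ref{sound} for that profile.
For small $\e$, the proposition applies on each of the corresponding intervals in $t$. Using it on
these intervals in turn, we obtain
\begin{equation}\label{l.4}
\cN\lesssim\e+\mu(1+\sqrt T)\lesssim\e.
\end{equation}
For the same reason, \eqref{k.3} holds on all of $[0,T]$ for the operator $P$ of \eqref{n.7}.

\subsection{Comparison with the linear wave}
We claim that $V_0=U-\e U_*-(0,\mu v^\e)$ satisfies
\begin{equation}\label{l.5}
\|V_0\|_{L^2_tH^N(B_4)}\lesssim\e^2\ell^2.
\end{equation}
From $\p_tX=u\circ X$, \eqref{l.4} and \eqref{l.2}, we have the crude bounds
\begin{equation}\label{l.6}
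\|X(t)-\id\|_{H^N(\cD)}+\|S(t)-S_*\|_{H^N}\lesssim\e(1+t).
\end{equation}
These will only be used when multiplied by $U_*$, which decays exponentially.

Let $p_j=\p_t^j(q-\e q_*)$. At $t=0$, the equations and \eqref{i.5} give
$\p_t^j(U-\e U_*)=O(\e^2)$ in $C_c^\infty$. Since $P_*q_*=0$,
$$Pp_j=P\p_t^jq-\e(P_S-P_*)\p_t^jq_*-\e g^{\alpha\beta}\p_\alpha\p_\beta\p_t^jq_*.$$
For $j\le N-1$, these three terms are $O(\e^2\ell)$ in $E^*$, by \eqref{n.8}, \eqref{l.6} and \eqref{n.2}
respectively. Hence
\begin{equation}\label{l.7}
\|p_j\|_{E^1}\lesssim\e^2\ell,\qquad j\le N-1.
\end{equation}

The velocity component $z_0$ of $V_0$ satisfies
\begin{align*}
\dv z_0&=-ap_1-\e(a-a_*)\p_tq_*+(a\p_tq-\kappa D_tq),\\
\curl(bz_0)&=-\e\curl\bigl((b-b_*)u_*\bigr).
\end{align*}
Thus $\|\mathbf Dz_0\|_E\lesssim\e^2\ell$ and $\|\curl(bz_0)\|_{L^2_tH^{N-1}}\lesssim\e^2$. By \eqref{e.2}
and \eqref{k.1}, we get $\|z_0\|_{L^2_tL^2(B_5)}\lesssim\e^2\ell^2$.

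We apply Lemma \ref{rec} to $V_0$ and $V_j=\p_t^j(U-\e U_*)$, $1\le j\le N$. Since $\dv v^\e=0$, the
resulting $R_j$ differ from those in \eqref{n.9} by
$$-\e\bigl((a-a_*)\p_t^{j+1}q_*,\ (b-b_*)\p_t^{j+1}u_*\bigr).$$
So they are $O(\e^2)$ in $L^2_tH^{N-1-j}(B_5)$. Together with \eqref{l.7}, this proves \eqref{l.5}.

\subsection{Convergence}
We insert $U=\e U_*+(0,\mu v^\e)+V_0$ in \eqref{n.6} and measure the errors in $L^1_tH^N(B_2)$. The cubic
term is $O(\e^3)$. The terms containing $V_0$ are $O(\e^3\ell^2)$, by \eqref{l.4} and \eqref{l.5}. The cross
term between $\e u_*$ and $\mu v^\e$ is $O(\e\mu)$. Hence
$$\Lambda=\e^2\mathcal Q_S(U_*)-\tfrac12\mu^2b'(S)|v^\e|^2+O(\e^3\ell^2).$$
Now compose with $X$ and integrate in time. By \eqref{l.6}, we may replace $S$ by $S_*$ and $X$ by the
identity in the first term, at a cost of $O(\e^3)$. We obtain, in $H^N(\cD)$,
$$\e^{-2}\Theta(t)+\Psi_t=\Psi-\frac\sigma2b'(\sigma s_0)\,\mu\int_0^t|v^\e\circ X|^2dt'+O(\e\ell^2).$$
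Also, \eqref{n.18} gives $X(t)=\id+\mu\int_0^tv^\e\circ X\,dt'+O(\e)$. We subtract the formulas for
$\Gamma$ and $Y$, and use \eqref{l.3}. This yields
$$d(t)\lesssim\e\ell^2+\mu\int_0^t\bigl(d(t')+e^{-\nu t'}+\e\bigr)dt'.$$
As $\mu T\le\bar\tau$, Gronwall's inequality gives $d\lesssim\e\ell^2$. This and \eqref{l.4} improve our
assumptions. So the solution exists up to time $\bar\tau/\mu$, and Theorem \ref{thm2} follows from
\eqref{l.2}.

\subsection{Sharpness}
It remains to prove Corollary \ref{cor}. Let $x_0$ be the given point. If $a'(S_*(x_0))\ne0$, take
$\varphi_0=0$ and $\varphi_1(x_0)=1$, and vary $\nabla\varphi_1(x_0)$. Otherwise, take $\varphi_1=0$ and
$\nabla\varphi_0(x_0)=(1,0,0)$, and vary the Hessian of $\varphi_0$ at $x_0$. In either case, the gradient
of $\mathcal Q_{S_*}(U_*)$ at $(0,x_0)$ can be made equal to any vector. We choose one that is not
parallel to $\nabla s_0(x_0)$.

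Since $\p_t\Psi_t=-\mathcal Q_{S_*}(U_*)$, there is then a time $t\ge0$ with
$\nabla\Psi_t\times\nabla s_0\not\equiv0$. Taking $(\varphi(t),\p_t\varphi(t))$ as new data replaces $\Psi$ by
$\Psi_t$. This proves the first assertion.

For any data with $\nabla\Psi\times\nabla s_0\not\equiv0$, we have $\varpi(0)\ne0$ and so $v(0)\ne0$. The
field $\varrho v-\Psi\nabla s_0$ is curl free at $\tau=0$, and hence orthogonal to $v$. Thus, at $\tau=0$,
$$0<\int\varrho|v|^2dx=\int\Psi\,v\cdot\nabla s_0\,dx=-\int\Psi\,\p_\tau s\,dx.$$
It follows that $\p_\tau s(0)\not\equiv0$. So $\|s(\tau)-s_0\|_\infty\gtrsim\tau$ and
$\|\varpi(\tau)\|_2\gtrsim1$ for small $\tau$. The corollary now follows from Theorem \ref{thm2}.

\begin{thebibliography}{99}
\bibitem{Al} T. Alazard: {\em Incompressible limit of the nonisentropic Euler equations with the solid wall
boundary conditions}. Adv. Differential Equations {\bf 10} (2005), 19--44.
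\bibitem{AM} D. G. Andrews and M. E. McIntyre: {\em An exact theory of nonlinear waves on a Lagrangian-mean
flow}. J. Fluid Mech. {\bf 89} (1978), 609--646.
\bibitem{CMD} G. P. Chini, Z. Malecha, and T. D. Dreeben: {\em Large-amplitude acoustic streaming}.
J. Fluid Mech. {\bf 744} (2014), 329--351.
\bibitem{CM} D. Christodoulou and S. Miao: {\em Compressible flow and Euler's equations}. International Press,
2014.
\bibitem{D} R. Danchin: {\em On the well-posedness of the incompressible density-dependent Euler equations in
the $L^p$ framework}. J. Differential Equations {\bf 248} (2010), 2130--2170.
\bibitem{DZ} S. Dyatlov and M. Zworski: {\em Mathematical theory of scattering resonances}. Amer. Math. Soc.,
2019.
\bibitem{G} P. Godin: {\em The lifespan of a class of smooth spherically symmetric solutions of the compressible
Euler equations with variable entropy in three space dimensions}. Arch. Ration. Mech. Anal. {\bf 177} (2005),
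479--511.
\bibitem{HY} F. Hou and H. Yin: {\em Delayed singularity formation for the three dimensional compressible Euler
equations with non-zero vorticity}. arXiv:2103.03474.
\bibitem{Full} {\em Inevitable shock formation from nontrivial pressure perturbations in 3-D full compressible
Euler equations}. Preprint, arXiv:2612.44884.
\bibitem{JK} F. John and S. Klainerman: {\em Almost global existence to nonlinear wave equations in three space
dimensions}. Comm. Pure Appl. Math. {\bf 37} (1984), 443--455.
\bibitem{KAB} J. T. Karlsen, P. Augustsson, and H. Bruus: {\em Acoustic force density acting on inhomogeneous
fluids in acoustic fields}. Phys. Rev. Lett. {\bf 117} (2016), 114504.
\bibitem{KSS} M. Keel, H. Smith, and C. D. Sogge: {\em Almost global existence for some semilinear wave
equations}. J. Anal. Math. {\bf 87} (2002), 265--279.
\bibitem{K} S. Klainerman: {\em Uniform decay estimates and the Lorentz invariance of the classical wave
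equation}. Comm. Pure Appl. Math. {\bf 38} (1985), 321--332.
\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang, and P. Yu: {\em Inevitable shock formation for 3-D compressible
Euler flows}. arXiv:2608.09843.
\bibitem{Maj} A. Majda: {\em Compressible fluid flow and systems of conservation laws in several space
variables}. Springer, 1984.
\bibitem{MS1} J. Metcalfe and C. D. Sogge: {\em Long time existence of quasilinear wave equations exterior to
star-shaped obstacles via energy methods}. SIAM J. Math. Anal. {\bf 38} (2006), 188--209.
\bibitem{MS2} J. Metcalfe and C. D. Sogge: {\em Global existence of null-form wave equations in exterior
domains}. Math. Z. {\bf 256} (2007), 521--549.
\bibitem{MST} J. Metcalfe, J. Sterbenz, and D. Tataru: {\em Local energy decay for scalar fields on time
dependent non-trapping backgrounds}. Amer. J. Math. {\bf 142} (2020), 821--883.
\bibitem{MeSc} G. M\'etivier and S. Schochet: {\em The incompressible limit of the non-isentropic Euler
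equations}. Arch. Ration. Mech. Anal. {\bf 158} (2001), 61--90.
\bibitem{MoSe} A. Morando and P. Secchi: {\em On 3D slightly compressible Euler equations}. Port. Math.
{\bf 61} (2004), no. 3.
\bibitem{MRS} C. S. Morawetz, J. V. Ralston, and W. A. Strauss: {\em Decay of solutions of the wave equation
outside nontrapping obstacles}. Comm. Pure Appl. Math. {\bf 30} (1977), 447--508.
\bibitem{R} J. Ralston: {\em Note on the decay of acoustic waves}. Duke Math. J. {\bf 46} (1979), 799--804.
\bibitem{Si1} T. C. Sideris: {\em Formation of singularities in three-dimensional compressible fluids}.
Comm. Math. Phys. {\bf 101} (1985), 475--485.
\bibitem{Si2} T. C. Sideris: {\em The lifespan of smooth solutions to the three-dimensional compressible Euler
equations and the incompressible limit}. Indiana Univ. Math. J. {\bf 40} (1991), 535--550.
\bibitem{SS} H. Smith and C. D. Sogge: {\em Global Strichartz estimates for nontrapping perturbations of the
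Laplacian}. Comm. Partial Differential Equations {\bf 25} (2000), 2171--2183.
\bibitem{Ste} E. M. Stein: {\em Harmonic analysis}. Princeton University Press, 1993.
\bibitem{St} J. Sterbenz: {\em Angular regularity and Strichartz estimates for the wave equation}, with an
appendix by I. Rodnianski. Int. Math. Res. Not. {\bf 2005}, 187--231.
\bibitem{T} M. E. Taylor: {\em Pseudodifferential operators and nonlinear PDE}. Birkh\"auser, 1991.
\bibitem{V} B. R. Vainberg: {\em On the short wave asymptotic behaviour of solutions of stationary problems and
the asymptotic behaviour as $t\to\infty$ of solutions of non-stationary problems}. Russian Math. Surveys
{\bf 30} (1975), no. 2, 1--58.
\end{thebibliography}
\end{document}
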